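\documentclass[11pt]{amsart}
\usepackage[leqno]{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{{\bf 1}}
\newcommand{\CLE}{{\rm CLE}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Rotation invariance of scaling limits]{Rotation invariance for scaling limits of reflection positive lattice models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the mirror symmetries of a lattice model can force its scaling limits to be invariant under all rotations. Consider a stationary random field on $\R^d$ that is reflection positive in two different pairs of orthogonal directions of a plane, and that satisfies a mild short-distance bound. We prove that all of its correlation functions are invariant under the rotations of this plane. Neither exact solvability nor scale invariance is assumed.

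For the critical Ising model on $\Z^3$, it follows that non-degenerate subsequential scaling limits with full Euclidean invariance exist, and that the scaling limit is Euclidean invariant if it exists. For the planar loop O($N$) model with $N=2\cos(\pi/k)$ and $k$ even, it follows that every subsequential limit of the cluster field is rotation invariant, at Nienhuis' critical point and on an interval of the dense phase.

The proof identifies the generator of rotations with the modular generator of an algebra of observables. This identification can be made from the two-point function alone.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{A motivation from discrete models}

Miller and Werner \cite{MW} single out the possible conformally invariant limits of an O($N$) loop model by comparing two numbers. The first is the probability that two opposite wired sides of a square lie on the same loop of a $\CLE_\kappa$, which they compute. The second is the same probability on the lattice. It equals $1/(1+N)$, because a quarter turn exchanges the two ways of joining the corners. The comparison gives $N=-2\cos(4\pi/\kappa)$.

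In this argument the lattice supplies a finite symmetry group, and the rest comes from the hypothesis of conformal invariance. The question left open is why this hypothesis should hold. Its first part is why finitely many rotations should become all rotations in the limit.

For critical FK-percolation on $\Z^2$ with $1\le q\le4$, this is now understood. Rotation invariance was derived from the star-triangle relation in \cite{DKKMO}, and convergence to $\CLE_\kappa$ has been obtained in \cite{ADHLM,OA1}. No such relation is available for an O($N$) model with a generic edge weight, or for the Ising model in three dimensions. We give an argument that uses only reflections, and that applies to both.

\subsection{Content of the present paper}

Let $d\ge2$. A \emph{random field} on $\R^d$ is a linear map $F\mapsto\phi(F)$ from real smooth compactly supported functions to real random variables with finite moments, such that
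$$\E[\phi(F_1)\cdots\phi(F_n)]=\int S_n(x_1,\dots,x_n)F_1(x_1)\cdots F_n(x_n)\,dx_1\cdots dx_n$$
for locally integrable \emph{correlation functions} $S_n$. It is \emph{stationary} if its law is invariant under translations. We call it \emph{regular} if there is $a\in(0,(d-1)/2)$ such that, for each $n\ge2$ and on each bounded set,
\begin{equation}\label{reg}
|S_n(x_1,\dots,x_n)|\le C\prod_{i=1}^n\delta_i^{-a},\qquad\text{where }\delta_i=\min_{j\ne i}|x_i-x_j|.
\end{equation}
The number $a$ plays the role of a scaling dimension. For the Ising spin, this dimension is $1/8$ when $d=2$ and is expected to be close to $0.518$ when $d=3$.

Let $e$ be a unit vector, and let $\theta$ be the reflection in the hyperplane $\{x\cdot e=0\}$. The field is \emph{reflection positive in the direction $e$} if its law is invariant under $\theta$ and $\E[\overline{\theta Z}\,Z]\ge0$ for every square integrable function $Z$ of the field in $\{x\cdot e>0\}$.

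\begin{theorem}\label{main}
Let $\phi$ be a stationary regular random field on $\R^d$, and let $\Pi$ be a two-dimensional subspace. Suppose that $\phi$ is reflection positive in four distinct directions of $\Pi$ that form two orthogonal pairs. Then every $S_n$ is invariant under all rotations of $\Pi$.
\end{theorem}

On $\Z^d$, one takes two axes and their two diagonals. One pair would not be enough, as a free field stretched along an axis shows. Some regularity is needed too. If $\chi$ is a massive free field in the plane, then $\partial_1^2\partial_2^2\chi$ is reflection positive along axes and diagonals but is not isotropic.

Our first application concerns the nearest-neighbor Ising model on $\Z^3$ at its critical temperature. Write $G(r)=\E[\sigma_0\sigma_{(r,0,0)}]$ and
$$\phi_L(F)=L^{-3}G(L)^{-1/2}\sum_{u\in\Z^3}F(u/L)\,\sigma_u .$$
Fix $b\in(3/2,2)$. We say that the scale $L$ is \emph{$A$-regular} if $(r+1)^bG(r)\le AL^bG(L)$ for all $0\le r\le L$. Convergence of fields will always mean convergence of finite-dimensional laws and of moments.

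\begin{theorem}\label{ising}
For each $A$, every sequence of $A$-regular scales tending to infinity has a subsequence along which $\phi_L$ converges. The law of any such limit is invariant under all isometries of $\R^3$, and $S_2(0,x)\ge1$ when $|x|_1<1$.

The set of $j$ such that $2^j$ is $9$-regular has positive lower density. If $G$ is regularly varying, then for some $A$ all scales are $A$-regular.
\end{theorem}

The function $G$ is regularly varying as soon as $G(\lfloor\lambda L\rfloor)/G(L)$ has a positive limit for each $\lambda>0$. So if the critical three-dimensional Ising model has a scaling limit in the usual sense, then this limit is Euclidean invariant.

Our second application concerns the loop O($N$) model on the hexagonal lattice. A configuration with $\ell$ loops and $m$ edges has weight $N^\ell x^m$. When $N\ge1$ and $Nx^2\le1$, there is a unique periodic Gibbs measure, and it has no infinite path \cite{DGPS}. The loops cut the set of faces into \emph{clusters}, whose adjacency graph is a tree.

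Take $N=2\cos(\pi/k)$ and put $s_j=\sin(\pi j/k)$. Given the loops, label the clusters by heights in $\{1,\dots,k-1\}$. We do so according to the stationary tree-indexed Markov chain with transition probabilities $s_{j\pm1}/(Ns_j)$ from $j$ to $j\pm1$, which is reversible for the weights $s_j^2$. Let $h_u$ be the height of the face $u$. When $k$ is even, define the \emph{cluster field}
$$Y_u=\sin(\pi h_u/2)/s_{h_u}.$$
We will see that $\E[Y_uY_v]$ is exactly the probability that $u$ and $v$ are in the same cluster. Let $\varpi(L)$ be half of the probability that the cluster of the origin reaches distance $L$, and put $\phi_L(F)=L^{-2}\varpi(L)^{-1}\sum_uF(u/L)Y_u$.

\begin{theorem}\label{loops}
Let $N=2\cos(\pi/k)$ with $k\ge4$ even. Suppose that $x=(2+\sqrt{2-N})^{-1/2}$ or that $x\in[1/\sqrt2,1/\sqrt N]$. Then every sequence $L\to\infty$ has a subsequence along which $\phi_L$ converges. The law of any such limit is invariant under all isometries of the plane, and its two-point function is positive near the diagonal.
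\end{theorem}

The first value of $x$ is Nienhuis' dilute critical point, and the interval lies in the dense phase. For $N=\sqrt2$, the relation of \cite{MW} predicts $\kappa=16/5$ and $\kappa=16/3$ respectively.

These results do not give conformal invariance, nor uniqueness of the subsequential limits. Theorem~\ref{loops} is about the cluster field, and we make no claim about the law of the loops themselves.

\subsection{Brief discussion of the related literature}

\begin{itemize}
\item For the planar Ising model, conformal covariance of spin correlations is proved in \cite{CHI}, and the limiting field is constructed in \cite{CGN}. We refer to \cite{DC} for the situation in three dimensions, where to our knowledge rotation invariance of the multi-point functions had not been established. Our only quantitative input there is a lower bound of Duminil-Copin and Panis \cite{DP}. Restricting to well-behaved scales is an idea from \cite{ADC}.
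\item Reflection positivity goes back to \cite{OS}, and to \cite{FILS} for lattice models. Spectral representations enter the recent proofs of Gaussian limits for planar height functions. They are combined with known rotation invariance in \cite{DKLM}, and with reflection positivity and a sum rule in \cite{OA2}. Our treatment of the two-point function is in a similar spirit. The main new step is the passage to all correlation functions of a non-Gaussian field.
\item This step uses ideas from algebraic quantum field theory. Bisognano and Wichmann \cite{BW} showed that in a Lorentz invariant theory the modular group of a wedge acts by boosts. Borchers \cite{Bo} showed that in two dimensions, conversely, the modular group produces boosts from locality and the spectrum condition. The study of the modular group on one-particle states appears in \cite{BGL,Mu}. We do not use these theorems directly, but our strategy comes from them.
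\item The height representation of loop models is due to Pasquier \cite{Pa}. The crossing estimates that we use for the O($N$) model come from \cite{DGPS,GHZ}.
\end{itemize}

\subsection{Structure of the paper}

In Section~\ref{Sdef} we set up the Hilbert space, and show that the second pair of mirrors confines the spectrum to a light cone. Section~\ref{Stwo} treats the two-point function. Section~\ref{Smain} reduces Theorem~\ref{main} to three lemmas, which are proved in Sections~\ref{Sloc} to~\ref{Sward}. Theorems~\ref{ising} and~\ref{loops} are derived in Section~\ref{Sdisc}. One appendix checks reflection positivity for the O($N$) model, and another states the classical facts (B1) to (B6) that we use.

\section{Defining the Hilbert space and the fields at a fixed time}\label{Sdef}

Until the end of Section~\ref{Sward}, $\phi$ satisfies the assumptions of Theorem~\ref{main}. Let $e$ be a unit vector in one of the four directions, and let $e^\perp$ be its rotation by $\pi/2$ in $\Pi$. We write $x=(\tau,y,\xi)$ with $\tau=x\cdot e$, $y=x\cdot e^\perp$ and $\xi\in\Pi^\perp$, and we call $\tau$ the time. When $d=2$, the variable $\xi$ is absent. Everything below holds for each choice of $e$.

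\subsection{The fields at a fixed time}

For $D>2a$ and a bounded set $B\subset\R^D$,
\begin{equation}\label{int}
\int_{B^n}\prod_i\delta_i^{-a}\,dx_1\cdots dx_n\le(Cn)^n .
\end{equation}
Indeed, there are at most $n^n$ ways to choose a nearest neighbor for each point. For almost every configuration, each component of the resulting graph is a tree with one doubled edge, and one can integrate starting from the leaves. Taking $D=d$ gives $\|\phi(F)\|_p\le C\|F\|_\infty$ for $F$ supported in a fixed bounded set. In particular, translations act continuously on square integrable functions of $\phi$.

Let $g$ be a test function of $(y,\xi)$, and let $(\chi_\eps)$ be an approximate identity in $\tau$. By \eqref{reg} and \eqref{int} with $D=d-1$, the variables $\phi(\chi_\eps\otimes g)$ are bounded in each $L^p$ by $C\|g\|_\infty$. The stationary process $\chi\mapsto\phi(\chi\otimes g)$ therefore has a finite spectral measure. Hence the limits
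$$\phi_\tau(g)=\lim_{\eps\to0}\phi\bigl(\chi_\eps(\cdot-\tau)\otimes g\bigr)$$
exist in $L^2$, and thus in each $L^p$. They are continuous in $\tau$, and $\phi(\chi\otimes g)=\int\chi(\tau)\phi_\tau(g)\,d\tau$. The variable $\phi_0(g)$ is invariant under $\theta$, and it is measurable with respect to the field in $\{\tau>0\}$. The variables $\phi_\tau(g)$ with $\tau>0$ generate the $\sigma$-field of this half-space.

\subsection{The Hilbert space}

We recall the construction of \cite{OS}. Consider the complex square integrable functions of the field in $\{\tau>0\}$, with the form $\E[\overline{\theta Z}Z']$. Let $\cH$ be the associated Hilbert space, whose scalar product is linear in the second variable. We write $[Z]$ for the class of $Z$ and put $\Omega=[1]$. Note that $\|[Z]\|\le\|Z\|_2$.

Let $Z_x$ be the translate of $Z$ by $x$. There are commuting self-adjoint operators $H\ge0$, $P$ and $Q=(Q_1,\dots,Q_{d-2})$, which annihilate $\Omega$, such that
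$$[Z_{(\tau,y,\xi)}]=e^{-\tau H+iyP+i\xi\cdot Q}[Z]\qquad\text{for }\tau\ge0 .$$

An \emph{observable} will be a bounded measurable function $A$ of finitely many variables $\phi_0(g_i)$. Its support is the union of the supports of the $g_i$. Since $A$ and $(\|A\|_\infty^2-|A|^2)^{1/2}$ are invariant under $\theta$, the map $[Z]\mapsto[AZ]$ is a bounded operator on $\cH$, with adjoint given by $\bar A$. We denote it by $A$ too. Likewise, for real $g$, the variable $\phi_0(g)$ defines a self-adjoint operator whose spectral projections are observables. It sends $[Z]$ to $[\phi_0(g)Z]$ whenever $\phi_0(g)Z\in L^2$.

\subsection{The light cone}

\begin{lemma}\label{cone}
The joint spectrum of $(H,P)$ lies in $\{(E,p):E\ge|p|\}$.
\end{lemma}

\begin{proof}
Let $Z$ depend on the field in the part of $\{\tau>0\}$ within distance $r/2$ of the origin. Such vectors are dense as $r$ varies. Let $\nu$ be the spectral measure of $(H,P)$ at $[Z]$. For $x\in\Pi$, put $\Gamma(x)=\E[\overline{\theta Z}Z_x]$, so that
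$$\Gamma(\tau,y)=\int e^{-\tau E+iyp}\,d\nu\qquad\text{for }\tau\ge0.$$

Choose unit vectors $m,m'$ along the other orthogonal pair, with $e=m\cos\vartheta+m'\sin\vartheta$ and $0<\vartheta<\pi/2$. Consider $x=(r+\alpha)m+(r+\beta)m'$ with $\alpha,\beta>0$. A hyperplane orthogonal to $m$ separates $\theta Z$ from $Z_x$. In the Hilbert space of the direction $m$, the number $\Gamma(x)$ is thus a matrix element of the semigroup at time $\alpha$, between vectors of norm at most $\|Z\|_2$. So for fixed $\beta$ it extends holomorphically to $\Re\alpha>0$, with modulus at most $\|Z\|_2^2$. The same holds with $\alpha$ and $\beta$ exchanged. By (B1), $\Gamma$ extends with the same bound to
$$|\arg\alpha|+|\arg\beta|<\pi/2 .$$

At $x=(\tau,i\eta)$ we have $\alpha=\tau\cos\vartheta-r\pm i\eta\sin\vartheta$ and $\beta=\tau\sin\vartheta-r\mp i\eta\cos\vartheta$. For large $\tau$, the above condition reads
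$$\eta^2\sin\vartheta\cos\vartheta<(\tau\cos\vartheta-r)(\tau\sin\vartheta-r).$$
Fix $\gamma<1$. For large $\tau$, the function $y\mapsto\Gamma(\tau,y)$ is then holomorphic near the segment $i[-\gamma\tau,\gamma\tau]$. By (B2), $\int e^{-\tau(E\pm\gamma p)}\,d\nu\le\|Z\|_2^2$. Letting $\tau\to\infty$ and then $\gamma\to1$ gives the claim.
\end{proof}

With $z=\tau+iy$ and $z'=\tau-iy$, we have
\begin{equation}\label{tube}
e^{-\tau H+iyP}=\exp\bigl(-z(H-P)/2-z'(H+P)/2\bigr).
\end{equation}
By the lemma, this is a holomorphic family of contractions on $\{\Re z>0,\ \Re z'>0\}$, and it is strongly continuous on the closure. Its values at imaginary $z$ and $z'$ are the unitary operators $U(t,y)=e^{itH+iyP}$, for $t,y\in\R$.

\section{The special case of the two-point function}\label{Stwo}

Put $\hat g(p,q)=\int g\,e^{iyp+i\xi\cdot q}$, and extend $\phi_0$ linearly to complex $g$. Both $\hat g(P,Q)\phi_0(g')\Omega$ and $\hat g'(P,Q)\phi_0(g)\Omega$ are equal to $\phi_0(g*g')\Omega$. So there is a measure $\rho$ such that, for every $g$, the spectral measure of $(H,P,Q)$ at $\phi_0(g)\Omega$ is $|\hat g(p,q)|^2\rho$.

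Multiplying a fixed $g$ by plane waves does not change $\|g\|_\infty$. Hence the $\rho$-mass of the set where $(p,q)$ lies in a unit ball is bounded uniformly over all such balls. As $|p|\le E$ on the support of $\rho$, a negative power of $1+E+|q|$ is integrable for $\rho$.

For a real test function $F$ of the variables $(t,y,\xi)$, define
$$v(F)=\int e^{itH}\phi_0(F(t,\cdot))\,\Omega\,dt .$$
Let $\cH_1$ be the closed complex span of these vectors. We identify $\cH_1$ with $L^2(\rho)$, so that $v(F)$ becomes $\hat F(E,p,q)=\int F\,e^{i(tE+yp+\xi\cdot q)}$. Let
$$\Lambda_s=\begin{pmatrix}\cosh s&\sinh s\\ \sinh s&\cosh s\end{pmatrix}$$
act on $(E,p)$ and on $(t,y)$.

\begin{lemma}\label{two}
The measure $\rho$ is invariant under $q\mapsto-q$ and under each $\Lambda_s$.
\end{lemma}

\begin{proof}
The function $S_2(0,x)$ is even in $x$, and it is invariant under the reflections in the directions $e$ and $e^\perp$. So it is even in $\xi$, which gives the first claim.

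For a complex test function $h$ on $\Pi^\perp$, consider the function on $\Pi$ given by
$$G_h(\tau,y)=\iint S_2\bigl((0,0,\xi'),(\tau,y,\xi)\bigr)\,\overline{h(\xi')}\,h(\xi)\,d\xi\,d\xi' .$$
For $\tau>0$, it equals $\int e^{-\tau E+iyp}|\hat h(q)|^2\,d\rho$ almost everywhere. The same holds after rotating $e$ by a multiple of $\pi/2$. So $G_h$ has a version that is continuous off the origin. Since $2a<d-1$, the bound \eqref{reg} gives $|G_h(x)|\le C|x|^{-a'}$ for $|x|\le1$, with some $a'\in(0,1)$.

Fix $r>0$. For real $\vartheta$, let $f(i\vartheta)$ be the value of $G_h$ at the point with polar coordinates $(r,\vartheta)$. Substituting $z=re^w$ and $z'=re^{-w}$ as in \eqref{tube} extends $f$ holomorphically to the strip $|\Im w|<\pi/2$. The rotated choices of $e$ extend it to the strips $|\Im w-j\pi/2|<\pi/2$, for $j\in\Z$. These extensions agree on the imaginary axis. So $f$ is an entire function with period $2\pi i$.

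If $|\Im w|\le\pi/4$, then $\Re z$ and $\Re z'$ are at least $\tau=re^{-|\Re w|}/\sqrt2$, so that $|f(w)|\le G_h(\tau,0)$. Arguing in the same way in the other strips, we get $|f(w)|\le Ce^{a'|\Re w|}$ in the whole plane. As $a'<1$, all non-constant terms vanish in the Laurent expansion of $f$ in powers of $e^w$.

So $f$ is constant. Taking $w$ real shows that
$$\int e^{-z(E-p)/2-z'(E+p)/2}\,|\hat h(q)|^2\,d\rho$$
depends only on $zz'$ when $z,z'>0$. Uniqueness of Laplace transforms, applied for each $h$, gives the second claim.
\end{proof}

We can therefore define a unitary group $e^{isK_1}$ and an antiunitary involution $J$ on $\cH_1$ by
$$(e^{isK_1}v)(E,p,q)=v(\Lambda_s(E,p),q),\qquad(Jv)(E,p,q)=\overline{v(E,p,-q)} .$$
They commute, so that $JK_1J=-K_1$. Moreover $e^{isK_1}v(F)=v(F\circ\Lambda_{-s})$.

\section{Main steps of the proof of Theorem~\ref{main}}\label{Smain}

At this stage, the boosts act only on $\cH_1$. We will find a unitary group on all of $\cH$ that extends them and that respects products of observables. This will transfer the symmetry of $S_2$ to every $S_n$.

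For an observable $A$, write $A(t)=e^{itH}Ae^{-itH}$. Let $\cM$ be the von Neumann algebra generated by all the $A(t)$ such that $A$ is supported in $\{y>|t|\}$. Define $\widetilde\cM$ in the same way with $\{y<-|t|\}$. Let $\cM'$ be the commutant of $\cM$.

\begin{lemma}\label{local}
One has $\widetilde\cM\subset\cM'$. Both $\cM\Omega$ and $\widetilde\cM\Omega$ are dense in $\cH$.
\end{lemma}

This allows us to apply the Tomita--Takesaki theorem to $(\cM,\Omega)$, which yields the required group.

\begin{lemma}\label{modular}
There is a self-adjoint operator $K$ on $\cH$ such that, for all real $s$ and all $F$,
$$e^{isK}\Omega=\Omega,\qquad e^{isK}\cM'e^{-isK}=\cM',\qquad e^{isK}v(F)=v(F\circ\Lambda_{-s}).$$
\end{lemma}

Let $\mathcal R=y\,\partial_\tau-\tau\,\partial_y$ be the generator of the rotations of $\Pi$. Call a monomial $\phi(F_1)\cdots\phi(F_n)$ \emph{ordered} if each $F_j$ has the form $\chi_j(\tau)g_j(y,\xi)$ with support in $\{\tau>0,\ y>0\}$, and if the support of $\chi_j$ lies strictly to the left of that of $\chi_{j+1}$. The last step shows that $K$ acts on such monomials as $\mathcal R$ does.

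\begin{lemma}\label{ward}
For each ordered monomial, the vector $[\phi(F_1)\cdots\phi(F_n)]$ is in the domain of $K$, and
$$K[\phi(F_1)\cdots\phi(F_n)]=\sum_{j=1}^n[\phi(F_1)\cdots\phi(\mathcal RF_j)\cdots\phi(F_n)] .$$
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{main}]
Take the scalar product of this identity with $\Omega$. Since $K\Omega=0$,
\begin{equation}\label{zero}
\sum_{j=1}^n\E[\phi(F_1)\cdots\phi(\mathcal RF_j)\cdots\phi(F_n)]=0 .
\end{equation}
Moving the origin changes $\mathcal R$ by a constant vector field. By stationarity, this does not affect the left-hand side. So \eqref{zero} holds for all product test functions with ordered time supports, whether or not they lie in the quadrant.

Let $\mathcal R^{(n)}$ be the sum of $\mathcal R$ acting on each of the $n$ points. As $S_n$ is symmetric, we have shown that $\mathcal R^{(n)}S_n=0$, in the sense of distributions, on the open set where the $\tau_i$ are distinct. Replacing $e$ by $e^\perp$ gives the same conclusion where the $y_i$ are distinct.

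Let $\bar x_i$ be the projection of $x_i$ on $\Pi$. Let $O$ be the set where
$$(\bar x_i-\bar x_j)\cdot(\bar x_k-\bar x_l)\ne0\qquad\text{for all }i\ne j\text{ and }k\ne l.$$
This set is open, has full measure, and is invariant under rotations of $\Pi$. At a point of $O$, one cannot have both $\tau_i=\tau_j$ and $y_k=y_l$. So $\mathcal R^{(n)}S_n=0$ on $O$, and $S_n$ is rotation invariant there. As $S_n$ is a locally integrable function, the theorem follows.
\end{proof}

\section{Proof of Lemma~\ref{local}}\label{Sloc}

We first show that influence propagates at speed at most one. Let $B$ be an observable supported in $\{y<0\}$, and let $A$ be one supported in $\{y>\ell\}$. We claim that $A(t)B=BA(t)$ for $|t|<\ell$.

Let $Z$ and $Z'$ be bounded functions of the field in $\{\tau>\tau_0,\ y<0\}$, for some $\tau_0>0$. Write $[Z]=e^{-\tau_0H}\Psi$ and $[Z']=e^{-\tau_0H}\Psi'$. For real $\tau$, put
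$$u(\tau)=\E\bigl[\overline{\theta Z'}\,B\,Z\,A_{(\tau,0,0)}\bigr].$$
We compute $u$ in two ways.

First use the direction $e^\perp$. The product $\overline{\theta Z'}BZ$ depends on the field in $\{y<0\}$, and $A$ depends on the field in $\{y>\ell\}$. So $u(\tau)$ is a matrix element of $e^{-\ell H^\perp\pm i\tau P^\perp}$, where $H^\perp$ and $P^\perp$ are the generators for that direction. By Lemma~\ref{cone}, $u$ extends holomorphically to the strip $|\Im\tau|<\ell$.

Next use the direction $e$. Ordering the factors by their times gives
$$u(\tau)=\begin{cases}\la[Z'],\,Be^{-\tau H}Ae^{-(\tau_0-\tau)H}\Psi\ra&\text{if }0<\tau<\tau_0,\\[2pt]
\la\Psi',\,e^{-(\tau_0+\tau)H}Ae^{\tau H}B[Z]\ra&\text{if }-\tau_0<\tau<0.\end{cases}$$
These expressions are holomorphic on $0<\Re\tau<\tau_0$ and on $-\tau_0<\Re\tau<0$ respectively, and they are continuous up to the imaginary axis. Their values at $\tau=-it$ are $\la[Z'],BA(t)[Z]\ra$ and $\la[Z'],A(t)B[Z]\ra$. For $|t|<\ell$, both are equal to $u(-it)$.

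It remains to see that the vectors $[Z]$ used here span a dense subspace. Suppose that $\Phi$ is orthogonal to all of them. Let $W$ be a bounded function of the field in a compact part of $\{\tau>0\}$. Then $[W]$ is in the range of $e^{-\eps H}$ for some $\eps>0$, so that $y\mapsto\la\Phi,e^{iyP}[W]\ra$ is real analytic by Lemma~\ref{cone}. This function vanishes for very negative $y$, and hence at $y=0$. So $\Phi=0$, and the claim is proved.

Now let $A(t)$ and $B(t')$ be generators of $\cM$ and $\widetilde\cM$. The supports of $A$ and $B$ are separated in the $y$ direction by more than $|t|+|t'|\ge|t-t'|$. By the claim and translation invariance, these operators commute. So $\widetilde\cM\subset\cM'$.

Density follows from the argument of Reeh and Schlieder (see \cite{SW}). Let $\Phi$ be orthogonal to $\cM\Omega$, and let $A_1,\dots,A_n$ be any observables. Consider the function
$$\la\Phi,\,U(w_1)A_1U(w_2)A_2\cdots U(w_n)A_n\Omega\ra,\qquad w_j\in\R^2 .$$
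It vanishes when $w_1$ is near $(0,y_0)$ for a large $y_0$ and the other $w_j$ are near $0$, because the vector is then in $\cM\Omega$. By \eqref{tube}, it is the boundary value of a bounded holomorphic function on a product of half-planes. By (B3), this function vanishes identically. In particular, $\Phi$ is orthogonal to $e^{-\tau_1H}A_1\cdots e^{-\tau_nH}A_n\Omega$ for all $\tau_j>0$. These are the classes of products of bounded functions of the field at positive times, so they span a dense subspace. Hence $\Phi=0$. The proof for $\widetilde\cM$ is the same. \qed

\section{Proof of Lemma~\ref{modular}}\label{Smod}

By Lemma~\ref{local}, $\Omega$ is cyclic for $\cM$ and for $\cM'$. Let $T$ be the closure of the antilinear map $A\Omega\mapsto A^*\Omega$, for $A\in\cM$. Put $\Delta=T^*T$ and $K=-(2\pi)^{-1}\log\Delta$. The first two assertions are then part of (B5). We need to show that $e^{isK}$ agrees with $e^{isK_1}$ on $\cH_1$.

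Let $F$ be real and supported in the wedge $\{y>|t|\}$. For each $t$, the self-adjoint operator $e^{itH}\phi_0(F(t,\cdot))e^{-itH}$ has its spectral projections in $\cM$, and $\Omega$ is in its domain. We truncate this operator, use that $T$ is closed, and integrate over $t$. This gives $Tv(F)=v(F)$. In the same way, since $\widetilde\cM\subset\cM'$, we get $T^*v(F)=v(F)$ when $F$ is supported in $\{y<-|t|\}$.

We compare $T$ with the closed antilinear operator $T_1=Je^{-\pi K_1}$ on $\cH_1$. Its adjoint in $\cH_1$ is $T_1^*=Je^{\pi K_1}$. Let $F$ be supported in $\{y>|t|\}$ again. For $s=s_0+i\vartheta$, write $(E_0,p_0)=\Lambda_{s_0}(E,p)$. Then
$$\Im\bigl((t,y)\cdot\Lambda_s(E,p)\bigr)=(tp_0+yE_0)\sin\vartheta ,$$
which is non-negative on the supports of $F$ and $\rho$ when $0\le\vartheta\le\pi$. Integration by parts shows that $\hat F(\Lambda_s(E,p),q)$ decays faster than any power of $1+E+|q|$, locally uniformly for $s$ in this closed strip. So $s\mapsto e^{isK_1}v(F)$ extends to an $\cH_1$-valued function that is continuous on the strip and holomorphic inside. Its value at $i\pi$ is
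$$\hat F(-E,-p,q)=\overline{\hat F(E,p,-q)} .$$
By (B6), this means that $e^{-\pi K_1}v(F)=Jv(F)$. In other words, $T_1v(F)=v(F)$.

The complex span of these vectors $v(F)$ is invariant under $e^{isK_1}$. It is also dense in $\cH_1$. Indeed, if $\Phi\in\cH_1$ is orthogonal to it and $F'$ is any test function, then $w\mapsto\la\Phi,U(w)v(F')\ra$ vanishes on an open set, and hence everywhere by \eqref{tube} and (B3). By (B6), the span is a core for $T_1$. Since $T$ and $T_1$ agree on this core, $T$ extends $T_1$.

The same argument in the opposite wedge, with the strip $-\pi\le\vartheta\le0$, shows that $T^*$ extends $T_1^*$. Therefore $\Delta=T^*T$ extends $T_1^*T_1=e^{-2\pi K_1}$, which is self-adjoint on $\cH_1$. It follows that $(1+\Delta)^{-1}$ coincides with $(1+e^{-2\pi K_1})^{-1}$ on $\cH_1$. So $\cH_1$ reduces $\Delta$, and $K=K_1$ on it. \qed

\section{Proof of Lemma~\ref{ward}}\label{Sward}

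We first check that the field can be applied at complex times.

\begin{lemma}\label{domain}
Let $Z$ be a polynomial in the field in $\{\tau>0\}$, and let $X=\phi_0(g)$ with $g$ real. For $\Re z>0$, the vector $e^{-zH}[Z]$ is in the domain of $X$, and $z\mapsto Xe^{-zH}[Z]$ is holomorphic.
\end{lemma}

\begin{proof}
For $\lambda\ge1$, consider $\one_{|X|>\lambda}e^{-zH}[Z]$. This function of $z$ is holomorphic, and its norm is at most $\|Z\|_2$. For real $z\ge0$ and every $m$, its norm is at most
$$\bigl\|\one_{|\phi_0(g)|>\lambda}\,Z_{(z,0,0)}\bigr\|_2\le\P[|\phi_0(g)|>\lambda]^{1/4}\|Z\|_4\le C_m\lambda^{-m}.$$
By (B4), the norm is $O(\lambda^{-m})$ for every $m$, locally uniformly on $\Re z>0$. It remains to sum over dyadic values of $\lambda$.
\end{proof}

Let $\Psi=[Z]$, where $Z$ is a polynomial in the field in $\{\tau>\tau_0\}$. Write $\Psi=e^{-\tau_0H}\Psi_0$, where $\Psi_0$ is the class of the translate of $Z$. For $0\le\Re\zeta<\tau_0$, define
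$$\phi(\zeta,g)\Psi=e^{-\zeta H}\phi_0(g)e^{-(\tau_0-\zeta)H}\Psi_0 .$$
By Lemma~\ref{domain}, this vector is continuous in $\zeta$, and holomorphic for $\Re\zeta>0$. For real $\zeta=\tau$, it equals $[\phi_\tau(g)Z]$. For $\zeta=-it$, it equals $e^{itH}\phi_0(g)e^{-itH}\Psi$.

We prove Lemma~\ref{ward} by induction on $n$. The case $n=0$ is $K\Omega=0$. Suppose that the lemma holds for $\Psi=[\phi(F_2)\cdots\phi(F_n)]$, and write $F_1=\chi_1\otimes g$. Choose $\tau_0$ so that $\chi_1$ is supported in $(0,\tau_0)$ and the other $F_j$ in $\{\tau>\tau_0\}$. Choose $\eps>0$ so that $g$ is supported in $\{y>\eps\}$. By the induction hypothesis, $K\Psi$ is also the class of a polynomial in the field in $\{\tau>\tau_0\}$. So $\phi(\zeta,g)K\Psi$ is defined.

\emph{Step 1: real time.} For a real test function $\chi$ supported in $(-\eps,\eps)$, put $F=\chi\otimes g$ and
$$\phi^{\rm r}(F)\Psi=\int\chi(t)\,\phi(-it,g)\Psi\,dt .$$
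We extend this notation linearly to finite sums of such functions. For $|t|<\eps$, the spectral projections of $e^{itH}\phi_0(g)e^{-itH}$ lie in $\cM$, and its domain contains $\Omega$ and $\Psi$. Hence
\begin{equation}\label{weak}
\la B\Omega,\phi^{\rm r}(F)\Psi\ra=\la Bv(F),\Psi\ra\qquad\text{for all }B\in\cM' .
\end{equation}
The same holds with $K\Psi$ in place of $\Psi$. It also holds with $F$ replaced by
$$\dot F=(y\,\partial_t+t\,\partial_y)F=\chi'\otimes(yg)+(t\chi)\otimes\partial_yg .$$

Put $\eta=\phi^{\rm r}(F)\Psi$. For $B\in\cM'$, the operator $B_s=e^{-isK}Be^{isK}$ is in $\cM'$. Applying \eqref{weak} to it gives
$$\la B\Omega,e^{isK}\eta\ra=\la B_s\Omega,\eta\ra=\la B\,e^{isK}v(F),\,e^{isK}\Psi\ra .$$
By Lemma~\ref{modular}, $e^{isK}v(F)$ has derivative $-v(\dot F)$ at $s=0$. So the right-hand side is differentiable there. By \eqref{weak} again, its derivative is $\la B\Omega,\eta'\ra$, where
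$$\eta'=i\phi^{\rm r}(F)K\Psi-\phi^{\rm r}(\dot F)\Psi .$$
Replacing $B$ by $B_s$ shows that the derivative at any $s$ is $\la B\Omega,e^{isK}\eta'\ra$. As $\cM'\Omega$ is dense, we get $e^{isK}\eta-\eta=\int_0^se^{iuK}\eta'\,du$. So $\eta$ is in the domain of $K$, and
\begin{equation}\label{real}
K\phi^{\rm r}(F)\Psi=\phi^{\rm r}(F)K\Psi+i\phi^{\rm r}(\dot F)\Psi .
\end{equation}

\emph{Step 2: back to Euclidean time.} Let $\Phi$ be in the domain of $K$. Define
\begin{align*}
\alpha(\zeta)&=\la K\Phi,\phi(\zeta,g)\Psi\ra-\la\Phi,\phi(\zeta,g)K\Psi\ra+\zeta\la\Phi,\phi(\zeta,\partial_yg)\Psi\ra,\\
\beta(\zeta)&=\la\Phi,\phi(\zeta,yg)\Psi\ra .
\end{align*}
Take the scalar product of \eqref{real} with $\Phi$, and use that $t=i\zeta$ when $\zeta=-it$. We obtain
$$\int\chi(t)\,\alpha(-it)\,dt=i\int\chi'(t)\,\beta(-it)\,dt$$
for every $\chi$ supported in $(-\eps,\eps)$. This says that $\beta(\zeta)+\int_0^\zeta\alpha$ is constant on the segment $i(-\eps,\eps)$. This function is holomorphic on $0<\Re\zeta<\tau_0$ and continuous up to the segment. By (B3) it is constant, so that $\alpha+\beta'=0$ on $(0,\tau_0)$.

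Integrate this last identity against $\chi_1(\tau)$. Since $\mathcal RF_1=\chi_1'\otimes(yg)-(\tau\chi_1)\otimes\partial_yg$, the result is
$$\Bigl\la K\Phi,\int\chi_1(\tau)\phi(\tau,g)\Psi\,d\tau\Bigr\ra=\Bigl\la\Phi,\int\chi_1(\tau)\phi(\tau,g)K\Psi\,d\tau+[\phi(\mathcal RF_1)\phi(F_2)\cdots\phi(F_n)]\Bigr\ra .$$
The integral on the left is $[\phi(F_1)\cdots\phi(F_n)]$. By the induction hypothesis, the integral on the right is the sum of the terms $j\ge2$ in Lemma~\ref{ward}. As $K$ is self-adjoint and $\Phi$ is arbitrary in its domain, the induction is complete. \qed

\section{Proofs of Theorems~\ref{ising} and~\ref{loops}}\label{Sdisc}

In both cases $\phi_L(F)=L^{-d}c_L^{-1}\sum_uF(u/L)Y_u$, where $(Y_u)$ is a bounded centered field that is invariant under lattice translations. We will check that for some $a<(d-1)/2$, all $n\ge2$ and all sites $u_1,\dots,u_n$,
\begin{equation}\label{disc}
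c_L^{-n}\bigl|\E[Y_{u_1}\cdots Y_{u_n}]\bigr|\le C_n\prod_i\min(1,\delta_i+1/L)^{-a},
\end{equation}
where the $\delta_i$ refer to the points $u_i/L$.

By \eqref{int}, this implies $\|\phi_L(F)\|_p\le C\|F\|_\infty$ uniformly in $L$, for $F$ supported in a fixed bounded set. A diagonal extraction then gives subsequential limits. These are stationary, and their moments have densities that satisfy \eqref{reg}. Reflection positivity passes to the limit for bounded continuous functions of finitely many variables $\phi(F)$, and then extends by density. So Theorem~\ref{main} applies as soon as the lattice field is reflection positive in suitable directions.

\subsection{Case of the Ising model}

The critical state is the limit of the free measures on boxes centered at the origin. No edge joins the two open sides of a plane $\{u_i=0\}$ or $\{u_i=\pm u_j\}$. Given the spins on such a plane, the two sides are thus independent with mirror-image laws. So the state is reflection positive for all these planes.

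The inequalities of \cite{MMS} state that $G$ is non-increasing and that
$$G(|u|_1)\le\E[\sigma_0\sigma_u]\le G(|u|_\infty).$$
The first bound gives $S_2(0,x)\ge1$ when $|x|_1<1$. At an $A$-regular scale, the second gives
$$\E[\sigma_0\sigma_u]/G(L)\le C\min\bigl(1,(|u|+1)/L\bigr)^{-b}.$$
Newman's inequality \cite{Ne} bounds each even correlation function by the sum over pairings of the products of two-point functions, and odd ones vanish. This yields \eqref{disc} with $a=b/2<1$. It also shows that the limits are sub-Gaussian, so that their moments determine their laws.

We apply Theorem~\ref{main} in each coordinate plane. The corresponding rotations, together with the translations and one reflection, generate all isometries of $\R^3$.

It remains to find regular scales. By \cite[Theorem~1.3]{DP}, for all large $n$,
$$G(n)\ge c\,\Bigl(\sum_{|u|_\infty\le4n}\E[\sigma_0\sigma_u]+n\sum_{r=0}^{2n}(r+2)G(r)\Bigr)^{-1}.$$
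Put $m(L)=\max_{r\le L}(r+1)^bG(r)$. The sum in brackets is at most $Cm(4n)n^{3-b}$, while $G(n)\le m(4n)n^{-b}$. Hence
\begin{equation}\label{growth}
m(L)\ge cL^{b-3/2}.
\end{equation}
If $m(2^{j+1})>m(2^j)$, then the new maximum is attained at some $r>2^j$, so that
$$m(2^j)<m(2^{j+1})\le3^b\,2^{jb}\,G(2^j)\le9\,m(2^j).$$
In that case $2^j$ is $9$-regular, and $m$ has increased by a factor of at most $9$. By \eqref{growth}, such $j$ have positive lower density.

Finally, suppose that $G$ is regularly varying with index $-b_0$. Since \eqref{growth} holds for every $b\in(3/2,2)$, we have $b_0\le3/2$. So $(r+1)^bG(r)$ is regularly varying with positive index, and it is therefore comparable to its running maximum. This completes the proof of Theorem~\ref{ising}. \qed

\subsection{Case of the O($N$) model}

We show in Appendix~\ref{App1} that the heights are reflection positive in six directions, at angles that are multiples of $\pi/6$. These include two orthogonal pairs. So we only need to establish \eqref{disc} and a lower bound.

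Put $f(j)=\sin(\pi j/2)/s_j$. Since $k$ is even, $\sin(\pi j/2)$ vanishes at $j=0$ and at $j=k$. Hence the transition kernel of the heights annihilates $f$. Moreover $f^2$ has mean one under the stationary law. So $\E[Y_uY_v]$ is the probability that no loop separates $u$ from $v$, as announced. More generally, given the loops, $Y_{u_1}\cdots Y_{u_n}$ has mean zero whenever some loop surrounds exactly one of the $u_i$. This happens in particular if, for some $i$, the cluster of $u_i$ stays within half of the distance from $u_i$ to the other points.

Color the clusters alternately $+$ and $-$, choosing between the two colorings with a fair coin. We use the following facts about this spin model.
\begin{itemize}
\item For $N\ge1$ and $Nx^2\le1$, it satisfies the strong FKG inequality and is monotone in the boundary conditions \cite{DGPS}.
\item For our values of $x$, it has the box-crossing property. That is, the probability that pluses cross a parallelogram of a given shape stays away from $0$ and $1$, uniformly in the scale and in the boundary conditions at a comparable distance. This is proved in \cite{DGPS} at Nienhuis' point, and in \cite{GHZ} combined with \cite{DGPS} on the interval.
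\end{itemize}
Let $B_r$ be the ball of radius $r$ for the graph distance. Let $\varpi(r,R)$ be the probability that pluses join $B_r$ to the boundary of $B_R$, so that $\varpi(R)=\varpi(0,R)$. An annulus of fixed modulus contains a circuit of pluses with probability bounded below. Gluing such circuits to arms with the FKG inequality gives
\begin{equation}\label{glue}
\varpi(R)\ge c\,\varpi(r)\,\varpi(r/2,R)\quad\text{for }r\le R,\qquad\E[Y_0Y_u]\ge c\,\varpi(R)^2\quad\text{for }u\in B_R .
\end{equation}
The second bound shows that the limits are non-degenerate.

Next, condition on the outermost circuit of pluses in $B_{2r}\setminus B_r$. By monotonicity, under any boundary conditions on $B_{2r}$, the probability of an arm of pluses from $0$ to distance $r$ is at most $C\varpi(r)$. We apply this to both signs, in disjoint balls around the $u_i$, and change radii by constant factors using \eqref{glue}. This gives
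\begin{equation}\label{arms}
\bigl|\E[Y_{u_1}\cdots Y_{u_n}]\bigr|\le C^n\prod_i\varpi(L\delta_i).
\end{equation}

We claim that $\varpi(r,R)\ge c(r/R)^a$ for $1\le r\le R$, with some $a<1/2$. By the box-crossing property, the probability that $m$ well-separated rectangles of a fixed large aspect ratio are all traversed lengthwise by loops decays exponentially in $m$. Under this hypothesis, Aizenman and Burchard \cite[Theorem~1.3]{AB} give an exponent $s\in(1,2)$ with the following property. With probability as close to one as we wish, every arc of a loop that lies in a box of size $R$ and has diameter of order $R$ meets at least $c(R/r)^s$ boxes of a grid of mesh $r$.

With probability bounded below, a rhombus of side $R$ is crossed from left to right by pluses and also by minuses. It is then crossed by an arc of a loop. Each box met by this arc is joined to distance $cR$ both by pluses and by minuses. There are $O((R/r)^2)$ boxes, so by stationarity this two-arm event has probability at least $c(r/R)^{2-s}$. By the FKG inequality and spin-flip symmetry, its probability is at most $\varpi(Cr,cR)^2$. After gluing once more, we get the claim with $a=1-s/2$.

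The claim and \eqref{glue} give $\varpi(r)\le C\varpi(L)(L/(r+1))^a$ for $r\le L$. With \eqref{arms}, this is \eqref{disc} with $C_n=C^n$. By \eqref{int}, the $n$-th moment of $\phi(F)$ is then at most $(Cn)^n$, so that the moments determine the law of any limit. Theorem~\ref{loops} now follows from Theorem~\ref{main}. \qed

\appendix

\section{Reflection positivity for discrete O($N$) models}\label{App1}

View the faces of the hexagonal lattice as the sites of the triangular lattice. Give a triangle the weight $w=1$ if its three heights are equal. Give it the weight $w=x(s_{j'}/s_j)^{1/6}$ if its heights are $j,j,j'$ with $|j-j'|=1$, and the weight $0$ otherwise. Fix the heights to be $j_0$ outside a large hexagon, and weight configurations by the product of $w$ over all triangles.

A loop visits as many triangles as it has edges, and it has six more convex corners than concave ones. A loop of length $m$, with height $j$ just outside and $j'$ just inside, thus contributes $x^ms_{j'}/s_j$. As $s_{j-1}+s_{j+1}=Ns_j$, the loops follow the O($N$) law with empty boundary conditions. Given the loops, the heights follow the Markov chain of the introduction, started from $j_0$.

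We choose $j_0$ with probability proportional to $s_{j_0}^2$, and let the hexagon grow. The loops converge to the Gibbs measure, which has no infinite path \cite{DGPS}. So the heights converge to those of Theorem~\ref{loops}. Reflection positivity is preserved by mixtures and limits, and it suffices to check it in a symmetric hexagon.

If the mirror is a line of the triangular lattice, each triangle lies on one side of it. The two sides are then conditionally independent with mirror-image laws, given the heights on the line.

Now let the mirror be perpendicular to a lattice line and pass through a site. The triangles that it cuts are paired into rhombi, each with two vertices on the mirror. Let $l,r$ be the heights of these two vertices, and let $i,i'$ be those of the other two. It is enough to check that, for each $l$ and $r$, the matrix
$$M(i,i')=w(l,i,i')\,w(r,i,i')$$
is positive semi-definite. There are three cases in which it is not zero.
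\begin{itemize}
\item If $|l-r|=2$, its only non-zero entry is on the diagonal.
\item If $|l-r|=1$, it reduces to a $2\times2$ block with positive diagonal and determinant $x^2-x^4\ge0$.
\item If $l=r$, put $t_i=(s_i/s_l)^{1/3}$ for the heights $i=l\pm1$ that are allowed. Then $M(l,l)=1$, $M(l,i)=x^2t_i$, $M(i,i)=x^2/t_i$ and $M(l-1,l+1)=0$. The Schur complement at $l$ is $1-x^2\sum_it_i^3=1-Nx^2\ge0$.
\end{itemize}

\section{Holomorphic functions and modular theory}\label{App2}

\begin{itemize}
\item[(B1)] \emph{Cross theorem} (see \cite{JP}). Let $\Gamma$ be continuous on $(0,\infty)^2$. Suppose that in each variable separately, it extends holomorphically to the right half-plane with modulus at most $C$. Then it extends holomorphically to $\{|\arg\alpha|+|\arg\beta|<\pi/2\}$, with modulus at most $C$.

\item[(B2)] \emph{Analytic characteristic functions} (see \cite[Chapter~7]{Lu}). Suppose that the Fourier transform of a finite positive measure on $\R$ extends holomorphically to a neighborhood of the segment $i[-\eta,\eta]$. Then the Fourier integral converges on this segment, and it equals the extension there.

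\item[(B3)] \emph{Boundary uniqueness}. Suppose that a function is holomorphic in a strip or half-plane, and that it extends continuously by zero to a boundary interval. Then it vanishes, by Schwarz reflection. Applying this one variable at a time gives the analogue for products of half-planes.

\item[(B4)] \emph{Two-constants theorem}. Let $f$ be holomorphic on $\{\Re z>0\}$ with values in a Hilbert space. Suppose that $\|f\|\le C$ everywhere, and that $\|f\|\le\delta\le C$ on the positive axis. Then $\|f(z)\|\le\delta^{1-\omega}C^{\omega}$, where $\omega=2|\arg z|/\pi$.

\item[(B5)] \emph{Tomita--Takesaki theorem} (see \cite[Section~2.5]{BR}). Let $\Omega$ be cyclic for a von Neumann algebra $\cM$ and for $\cM'$. The map $A\Omega\mapsto A^*\Omega$, for $A\in\cM$, has a closure $T$. Its adjoint satisfies $T^*B\Omega=B^*\Omega$ for $B\in\cM'$. The operator $\Delta=T^*T$ is self-adjoint, positive and injective, and $\Delta\Omega=\Omega$. Conjugation by $\Delta^{is}$ preserves $\cM$ and $\cM'$ for all real $s$.

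\item[(B6)] \emph{Two consequences of the spectral theorem}. Let $K$ be self-adjoint. Suppose that $s\mapsto e^{isK}v$ extends continuously to $\{0\le\Im s\le\pi\}$, and holomorphically inside. Then $v$ is in the domain of $e^{-\pi K}$, and $e^{-\pi K}v$ is the value at $i\pi$. Moreover, a subspace of this domain that is dense in the Hilbert space and invariant under $e^{isK}$ is a core for $e^{-\pi K}$.
\end{itemize}

\end{document}
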